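\documentclass[12pt, oneside]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[left=1in, right=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bT}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sS}{\mathcal S}
\newcommand{\sX}{\mathcal X}
\newcommand{\kz}{\boldsymbol z}
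\newcommand{\kw}{\boldsymbol w}
\newcommand{\kb}{\boldsymbol b}
\newcommand{\kZ}{\boldsymbol Z}
\newcommand{\kB}{\boldsymbol B}
\newcommand{\kg}{\boldsymbol\gamma}
\newcommand{\bmo}{\mathrm{bmo}}
\newcommand{\linf}{L^{\infty}}
\newcommand{\sinf}{\sS^{\infty}}
\newcommand{\sibm}{\sinf\times\bmo}
\newcommand{\lya}{\mathbf L}
\newcommand{\ict}{\int_{\cdot}^T}
\newcommand{\tot}{\tfrac12}
\newcommand{\eps}{\varepsilon}
\newcommand{\Yk}{Y^{(k)}}
\newcommand{\Yl}{Y^{(l)}}
\newcommand{\Zk}{\kZ^{(k)}}
\newcommand{\Zl}{\kZ^{(l)}}
\newcommand{\gk}{g^{(k)}}
\newcommand{\Sk}{S^{(k)}}

\begin{document}

\title{Existence for non-Markovian Quadratic BSDE Systems without Triangularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a system of BSDEs with a bounded terminal condition has a solution in $\sibm$ whenever its driver is continuous in $(y,\kz)$ and satisfies the a-priori boundedness condition (AB). This removes triangularity, Malliavin regularity and local Lipschitz continuity from the existence theorem of Jackson and \v Zitkovi\'c. No smallness or Markovian assumption takes their place. The proof rests on a compactness principle for families of adapted processes which can be pasted together backward in time. The same principle gives existence for exponentially integrable terminal conditions, a Peano theorem for systems with continuous drivers of linear growth, and Nash equilibria in path-dependent games with any number of players.
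\end{abstract}

\section{Introduction}

\subsection{Backward stochastic differential equations}

This paper concerns the backward stochastic differential equation (BSDE)
\begin{align}\label{bsde}
 Y=\xi+\ict f(\cdot,Y,\kZ)\,dt-\ict \kZ\,d\kB ,
\end{align}
driven by a $d$-dimensional Brownian motion $\kB$. The data are an $\R^n$-valued terminal condition $\xi$ and a random driver $f$. The unknowns $Y$ and $\kZ$ take values in $\R^n$ and $(\R^d)^n$ and must be adapted to the filtration of $\kB$. The equation is quadratic if $f$ grows at most quadratically in $\kz$, and Markovian if the data depend on $\omega$ only through the current state of a diffusion.

Pardoux and Peng \cite{PP90} solved \eqref{bsde} for Lipschitz drivers in every dimension. When $n=1$, existence requires only continuity and a growth condition. This was shown by Lepeltier and San Mart\'in \cite{LSM97} for linear growth, by Kobylanski \cite{Kob00} for quadratic growth and bounded $\xi$, and by Briand and Hu \cite{BH06} for exponentially integrable $\xi$. These proofs use the comparison principle to make approximate solutions converge, and that principle is not available for systems. The solvability of quadratic systems is one of the problems posed by Peng in \cite{Pen99}. Frei and dos Reis \cite{FdR11} found one with bounded data and no solution, so some hypothesis beyond quadratic growth is needed.

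Smallness is one such hypothesis; see \cite{Tev08}, \cite{HR19} and, for weak interactions, \cite{HSZ26}. For large data, Xing and \v Zitkovi\'c \cite{XZ18} developed a general Markovian theory. They combine a condition called (AB), which bounds $Y$, with a structural condition of Bensoussan and Frehse \cite{BF02}, and they obtain compactness from H\"older estimates. Without the Markov property, the general results for large data restrict the \emph{increments} of $f$ in $\kz$, so that the difference of two solutions can be estimated. This is the case for the diagonal systems of \cite{HT16,FHT23} and the triangular systems of \cite{Luo20}. Jackson and \v Zitkovi\'c \cite[Theorem 3.5]{JZ22} proved existence and uniqueness for all drivers which are triangular, Malliavin regular and satisfy (AB). Other structures are treated in \cite{CN15,Jac23}. Fan, Hu and Tang \cite{FHT25,FHT26} work without Malliavin regularity and allow small quadratic terms above the diagonal, under further growth conditions.

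Very recently, Wang \cite{Wan26} went beyond this framework for the family
\begin{align}\label{wang}
 f^i(z)=z^i(z^1+z^2)-\tfrac{\alpha_i}{2}|z^i|^2,\qquad n=2,\ d=1,
\end{align}
which includes a game left open in \cite[Section 6.4]{Jac23}. It is shown there that every bounded terminal condition admits a solution, and that uniqueness can fail. The proof uses the explicit form of \eqref{wang}.

\subsection{Our results}

\paragraph{Quadratic systems under (AB) alone.}
The condition (AB) asks that
\[
 a_m^Tf(\cdot,y,\kz)\le \rho+\tot|a_m^T\kz|^2,\qquad m=1,\dots,M,
\]
for some vectors $a_m$ which positively span $\R^n$ and some process $\rho$ with bounded integral. Our main result, Theorem \ref{thm:main}, states that \emph{every} driver which is continuous in $(y,\kz)$ and satisfies (AB) admits a solution in $\sibm$, for every bounded $\xi$ and all $n$ and $d$. A weaker condition, (wAB), is in fact enough.

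The theorem contains the existence statement of \cite[Theorem 3.5]{JZ22} and the existence theorem of \cite{Wan26} for \eqref{wang}. In particular, it answers the question about Malliavin regularity in \cite[Remark 3.17]{JZ22}. It also gives a non-Markovian counterpart of the existence theory of \cite{XZ18} in which the Bensoussan--Frehse condition is not needed. Theorem \ref{thm:unbounded} extends the existence theorem of \cite{BH06} to systems in the same way. In Section \ref{sec:game} we apply the main result to $n$-player games and to the equilibrium system of \cite{KXZ22}.

\paragraph{BSDEs with continuous coefficients.}
Our approach does not estimate the difference of two solutions in terms of the data. It uses a simple feature of backward equations: two approximate solutions on $[t,T]$ can be pasted along any event in $\sF_t$, and the result can be continued back to time $0$. Theorem \ref{thm:compact} shows that this feature and a pathwise bound produce a sequence of approximate solutions which converges in probability at all dyadic times, on the original probability space. The sequence is not, in general, a subsequence of one given in advance.

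This has a consequence even for drivers of linear growth: continuity in $(y,\kz)$ implies existence in every dimension (Theorem \ref{thm:peano}). To our knowledge, this was previously known for systems only in the Markovian case \cite{HLP97}, or under additional conditions on $f$. Weak solutions, on an enlarged space, were constructed in \cite{BER05,BR14} for drivers which are independent of $\kz$ or affine in $\kz$.

The ingredients of Theorem \ref{thm:compact} are classical. They are measurable subsequences \cite{KS01}, the passage to a minimal inverse system, and the Mittag-Leffler argument for inverse limits \cite{Bou}. Sets of pointwise limits of approximate continuation values were used for discrete-time games by Mertens and Parthasarathy \cite{MP03}. They also appear in \cite{Wan26}, where they are refined to a self-reproducing family.

\paragraph{The role of triangularity.}
For triangular drivers the solution is unique by \cite{JZ22}. Triangularity cannot be removed from that half of the theorem. This is already shown by \cite{Wan26}, and Example \ref{exa:nonunique} gives a short explicit illustration.

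\subsection{Structure of the paper}
Notation is collected in the next subsection. Section \ref{sec:cont} proves the compactness principle and applies it to bounded drivers. Section \ref{sec:quad} states and proves the main result and its companions, and Section \ref{sec:game} contains the applications.

\subsection{Notations and preliminaries}

\paragraph{The probabilistic setup.}
The horizon $T<\infty$ and the dimensions $n,d$ are fixed, and constants may depend on them without mention. We write $(\sF_t)_{0\le t\le T}$ for the augmented filtration of $\kB$ and $\bE_\tau$ for $\bE[\,\cdot\,|\sF_\tau]$. Every martingale has a continuous version, which we always use. The dyadic times are
\[
 \bT_N=\{jT2^{-N}:0\le j\le 2^N\},\qquad \bT=\textstyle\bigcup_{N\geq 0}\bT_N .
\]

\paragraph{Conventions for multi-dimensional processes.}
As in \cite{JZ22}, bold symbols have entries in $\R^d$. For $a\in\R^n$, $\kz\in(\R^d)^n$ and $h\in C^2(\R^n)$, we regard $Dh$ as a row vector and set
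\[
 a^T\kz=\sum_i a^i\kz^i\in\R^d,\qquad D^2h(y)[\kz]=\sum_{i,j}\partial_{ij}h(y)\,\kz^i\cdot\kz^j .
\]
Vectors $a_1,\dots,a_M$ \define{positively span} $\R^n$ if every vector is a combination of them with nonnegative coefficients. In that case $|v|_a\coloneqq\max_m a_m^Tv$ is positive for $v\ne0$. By compactness of the unit sphere, there is then a constant $c_a$ such that
\begin{align}\label{span}
 |v|\le c_a|v|_a\quad\text{for all }v\in\R^n .
\end{align}

\paragraph{Spaces of processes.}
\begin{itemize}
\item $L^0(\sF_t)$ is the space of $\R^n$-valued $\sF_t$-measurable random vectors with the metric $\bE[|\eta-\eta'|\wedge1]$. It is complete, and it is separable because $\sF_t$ is countably generated up to null sets.
\item $\sS^0$ is the space of continuous adapted processes, and $\sS^p$ consists of those with $\sup_t|Y_t|\in L^p$.
\item $L^{q,0}$ is the space of progressive $\gamma$ with $\int_0^T|\gamma|^q\,dt<\infty$ a.s., and $L^{q,p}$ consists of those with $(\int_0^T|\gamma|^q\,dt)^{1/q}\in L^p$.
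\item $\bmo$ is the space of progressive $\gamma$ with $\norm{\gamma}^2_{\bmo}=\sup_\tau\norm{\bE_\tau\int_\tau^T|\gamma|^2dt}_{\linf}<\infty$, where $\tau$ runs through the stopping times.
\end{itemize}

\paragraph{Drivers and solutions.}
A \define{driver} is a map $f:[0,T]\times\Omega\times\R^n\times(\R^d)^n\to\R^n$ which is progressive in $(t,\omega)$ and continuous in $(y,\kz)$. Terminal conditions are $\sF_T$-measurable. A \define{solution} is a pair $(Y,\kZ)\in\sS^0\times L^{2,0}$ for which $f(\cdot,Y,\kZ)\in L^{1,0}$ and \eqref{bsde} holds. If $\kZ$ is in $\bmo$ or $L^{2,2}$, then $\int\kZ\,d\kB$ is a martingale, as required in \cite{JZ22}.

\paragraph{Quoted results.}
Apart from standard stochastic calculus, our existence proofs use three facts.
\begin{enumerate}
\item[(F1)] If $\xi\in L^2$ and $f$ is bounded and uniformly Lipschitz in $(y,\kz)$, then \eqref{bsde} has a solution in $\sS^2\times L^{2,2}$ \cite{PP90}.
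\item[(F2)] If $u_k\in L^0(\sF_t)$ and $\sup_k|u_k|<\infty$ a.s., then there are $\sF_t$-measurable $\N$-valued random variables $\sigma_1<\sigma_2<\cdots$ such that $u_{\sigma_j}$ converges a.s.\ \cite[Lemma 2]{KS01}.
\item[(F3)] If $\kg\in\bmo$ is $\R^d$-valued, then $\mathcal E(\int\kg\,d\kB)_T$ is the density of a probability measure $\bQ\sim\bP$, and $\bmo(\bQ)=\bmo$ \cite[Theorems 2.3 and 3.6]{Kaz94}.
\end{enumerate}

\section{BSDE with continuous coefficients}\label{sec:cont}

\subsection{A compactness principle}

Fix finite nonnegative random variables $\Gamma_t$, $t\in\bT$. For $F\subseteq\bT$ we equip
\[
 \sX_F=\prod_{t\in F}\{\eta\in L^0(\sF_t):|\eta|\le\Gamma_t\}
\]
with the product topology, and we write $\pi_F$ for restriction to the coordinates in $F$. For $A\subseteq\sX_F$ and $t\in F$ we put $A^{\ge t}=\pi_{F\cap[t,T]}(A)$. Recall that a set of families of random vectors is \define{$\sG$-decomposable} if, together with $x$ and $x'$, it contains $x1_G+x'1_{G^c}$ for each $G\in\sG$. This property passes to closures, intersections and restrictions.

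\begin{definition}
A set $A\subseteq\sX_F$ is \define{backward decomposable} if it is nonempty and $A^{\ge t}$ is $\sF_t$-decomposable for each $t\in F$.
\end{definition}

In other words, two elements of $A$ can be pasted from time $t$ on, and the result extends to an element of $A$. Nothing is assumed about the values of this extension before time $t$. Restricting a backward decomposable set to fewer coordinates gives a backward decomposable set.

\begin{theorem}\label{thm:compact}
Let $\sA_1\supseteq\sA_2\supseteq\cdots$ be backward decomposable subsets of $\sX_{\bT}$. Then there exist $\Yk\in\sA_k$, $k\in\N$, such that $\Yk_t$ converges in probability for every $t\in\bT$.
\end{theorem}

We first treat finitely many times.

\begin{lemma}\label{lem:finite}
Let $F\subseteq\bT$ be finite and let $A_1\supseteq A_2\supseteq\cdots$ be backward decomposable subsets of $\sX_F$. Then $\bigcap_k\overline{A_k}$ is backward decomposable, and in particular nonempty.
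\end{lemma}

\begin{proof}
Write $F=\{t_1<\dots<t_r\}$ and set $C_i=\bigcap_k\overline{A_k^{\ge t_i}}$, which is $\sF_{t_i}$-decomposable. Let $C_{r+1}$ be the one-point space $\sX_\emptyset$. We claim that deleting the coordinate $t_i$ maps $C_i$ onto $C_{i+1}$, for $1\le i\le r$. The claim shows that $C_1\neq\emptyset$ and $C_1^{\ge t_i}=C_i$, which proves the lemma.

The image of $C_i$ lies in $C_{i+1}$ by continuity. Conversely, let $v\in C_{i+1}$. We can choose $(u_k,v_k)\in A_k^{\ge t_i}$, where $u_k$ is the coordinate at $t_i$, with $v_k$ so close to $v$ that $v_k\to v$ a.s. Since $|u_k|\le\Gamma_{t_i}$, (F2) gives $\sF_{t_i}$-measurable indices $\sigma_j\ge j$ such that $u_{\sigma_j}$ converges a.s.\ to some $u\in L^0(\sF_{t_i})$.

For $N\ge j$, the pair $(u_{\sigma_j\wedge N},v_{\sigma_j\wedge N})$ is obtained by pasting finitely many elements of $A_j^{\ge t_i}$ along an $\sF_{t_i}$-measurable partition. It therefore belongs to $A_j^{\ge t_i}$. Letting $N\to\infty$ gives
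\[
 (u_{\sigma_j},v_{\sigma_j})\in\overline{A_j^{\ge t_i}} .
\]
These pairs converge a.s.\ to $(u,v)$, and the sets on the right decrease in $j$. Hence $(u,v)\in C_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Abbreviate $\pi_N=\pi_{\bT_N}$. Call a sequence $(K_N)_{N\ge0}$ a \emph{tower} if each $K_N$ is a closed, backward decomposable subset of $\sX_{\bT_N}$ and $\pi_N(K_{N+1})\subseteq K_N$. We order towers by termwise inclusion. By Lemma \ref{lem:finite}, the sets
\[
 K^0_N=\bigcap_k\overline{\pi_N(\sA_k)}
\]
form a tower.

\emph{Step 1: a minimal tower.} Consider a chain of towers and fix $N$. Their $N$-th terms form a totally ordered family of closed subsets of a separable metric space. By the Lindel\"of property, the intersection of this family is the intersection of a decreasing sequence of its members. It is thus backward decomposable by Lemma \ref{lem:finite}. So the termwise intersection of a chain of towers is a tower, and Zorn's lemma gives a minimal tower $(K_N)$ contained in $(K^0_N)$.

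\emph{Step 2: $\pi_N(K_{N+1})$ is dense in $K_N$.} Fix $N$, and set $K_j'=\overline{\pi_j(K_{N+1})}$ for $j\le N$ and $K'_j=K_j$ for $j>N$. Lemma \ref{lem:finite}, applied to constant sequences, shows that these sets are backward decomposable. They form a tower contained in $(K_j)$, so $K_N'=K_N$ by minimality.

\emph{Step 3: the limit.} For families defined at least on $\bT_N$, let $d_N(x,x')=\max_{t\in\bT_N}\bE[|x_t-x'_t|\wedge1]$. Start from any $x^{(0)}\in K_0$ and use Step 2 to choose successively
\[
 x^{(N+1)}\in K_{N+1}\quad\text{with}\quad d_N(x^{(N+1)},x^{(N)})\le2^{-N}.
\]
For $t\in\bT_j$, the sequence $(x^{(N)}_t)_{N\ge j}$ is Cauchy in $L^0(\sF_t)$; let $x_t$ be its limit. Since $\pi_kx^{(N)}\in K_k$ for $N\ge k$ and $K_k$ is closed, we have $\pi_kx\in K_k\subseteq\overline{\pi_k(\sA_k)}$. Choose $\Yk\in\sA_k$ with $d_k(\Yk,x)\le1/k$. Then $\Yk_t\to x_t$ in probability for each $t\in\bT$.
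\end{proof}

\subsection{Existence for bounded drivers}

The solutions of a single sequence of regularized equations do not form a backward decomposable set. They do once the regularization parameter is allowed to depend on $(t,\omega)$.

\begin{proposition}\label{pro:bounded}
If $\xi\in L^2$ and $f$ is a bounded driver, then \eqref{bsde} has a solution in $\sS^2\times L^{2,2}$.
\end{proposition}

\begin{proof}
Suppose that $|f|\le K$, and let $f^{(j)}$ be the convolution of $f$ in $(y,\kz)$ with a standard mollifier of radius $1/j$. Each $f^{(j)}$ is a driver which is bounded by $K$ and uniformly Lipschitz. For every $(t,\omega)$ we have $f^{(j)}\to f$ locally uniformly in $(y,\kz)$.

Consider the triples $(Y,\kZ,\nu)$ such that $(Y,\kZ)\in\sS^2\times L^{2,2}$, the process $\nu$ is progressive with values in $\{k,k+1,\dots\}$, and
\begin{align}\label{switch}
 Y=\xi+\ict g\,dt-\ict\kZ\,d\kB,\qquad g_t=f^{(\nu_t)}(t,Y_t,\kZ_t).
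\end{align}
Let $\sA_k$ be the set of the corresponding families $(Y_t)_{t\in\bT}$. These sets decrease in $k$, are nonempty by (F1), and lie in $\sX_{\bT}$ for $\Gamma_t=\bE_t|\xi|+KT$.

Take two such triples, a time $t\in\bT$ and an event $G\in\sF_t$. On $[t,T]$, use the first triple on $G$ and the second on $G^c$. The result satisfies \eqref{switch} on $[t,T]$. By (F1) it extends to $[0,T]$, with $\nu=k$ on $[0,t)$. Thus $\sA_k$ is backward decomposable. Theorem \ref{thm:compact} now gives triples $(\Yk,\Zk,\nu^{(k)})$ with $\nu^{(k)}\ge k$ such that $\Yk_s$ converges in probability for each $s\in\bT$. Let $\gk$ be the corresponding processes in \eqref{switch}.

We have $|\Yk-\Yl|\le2KT$ and
\[
 \bE|\Yk_t-\Yl_t|\le\bE|\Yk_s-\Yl_s|+2K(s-t)\quad\text{for }t\le s .
\]
Taking $s\in\bT$ close to $t$, we see that the left side tends to $0$ as $k,l\to\infty$, for every $t\in[0,T]$. By It\^o's formula and bounded convergence,
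\[
 \bE\int_0^T|\Zk-\Zl|^2dt\le4K\,\bE\int_0^T|\Yk-\Yl|\,dt\to0 .
\]
So $(\Yk,\Zk)$ converges in $L^{2,2}$, and a.e.\ along a subsequence, to a pair $(Y,\kZ)$. Since $\nu^{(k)}\ge k$, along this subsequence $\gk\to f(\cdot,Y,\kZ)$ boundedly and a.e. By \eqref{switch}, $\Yk$ then converges in $\sS^2$, and the limit solves \eqref{bsde}.
\end{proof}

\section{Quadratic BSDE}\label{sec:quad}

\subsection{The main result}

\begin{definition}
A driver $f$ is said to
\begin{itemize}
\item \define{satisfy (AB)} if there are a nonnegative $\rho\in L^{1,\infty}$ and vectors $a_1,\dots,a_M$ positively spanning $\R^n$ such that, for all $m$, $y$ and $\kz$,
\[
 a_m^Tf(\cdot,y,\kz)\le\rho+\tot|a_m^T\kz|^2;
\]
\item \define{satisfy (wAB)} if there are $\rho$ and $\{a_m\}$ as above, a constant $L\geq0$ and a nondecreasing $\psi:[0,\infty)\to[0,\infty)$ such that, for all $m$, $y$ and $\kz$,
\begin{align}\label{wab}
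 a_m^Tf(\cdot,y,\kz)\le\rho+L|y|+\psi(|y|)(1+|\kz|)\,|a_m^T\kz|;
\end{align}
\item be \define{triangular} if there are a constant $L$ and a nondecreasing concave $\kappa\geq 0$, with $\kappa(x)/x\to0$ as $x\to\infty$, such that $|f(\cdot,0,0)|\le L$ and, for all $i$, $y,y'$ and $\kz,\kz'$,
\begin{align*}
 |f^i(\cdot,y',\kz')-f^i(\cdot,y,\kz)|\le{}& L|y'-y|+L\sum_{j\le i}\big(1+|y|+|y'|+|\kz|+|\kz'|\big)|\kz'^j-\kz^j|\\
 &+L\sum_{j>i}\big(1+|y|+|y'|+\kappa(|\kz|)+\kappa(|\kz'|)\big)|\kz'^j-\kz^j| .
\end{align*}
\end{itemize}
\end{definition}

The first and third conditions are those of \cite{JZ22}. The second is the weak form of (AB) from \cite{XZ18}, with growth in $y$ added. It is implied by (AB), since $|a_m^T\kz|^2\le|a_m||\kz||a_m^T\kz|$.

\begin{theorem}\label{thm:main}
Let $\xi\in\linf$ and let $f$ be a driver which satisfies (AB) or, more generally, (wAB). Then \eqref{bsde} has a solution $(Y,\kZ)\in\sibm$ with
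\[
 \norm{Y}_{\sinf}+\norm{\kZ}_{\bmo}\le C,\qquad C=C\big(\norm{\xi}_{\linf},\norm{\rho}_{L^{1,\infty}},\{a_m\},L,\psi\big).
\]
If $f$ is also triangular, then this is the only solution in $\sibm$.
\end{theorem}

The same method gives two results for unbounded data.

\begin{theorem}\label{thm:unbounded}
Let $a_1,\dots,a_M$ positively span $\R^n$, let $\beta\ge0$, and let $\rho\in L^{1,0}$ be nonnegative. Suppose that the driver $f$ satisfies
\begin{align}\label{abbeta}
 a_m^Tf(\cdot,y,\kz)\le\rho+\beta|y|_a+\tot|a_m^T\kz|^2\quad\text{for all }m,y,\kz,
\end{align}
and that $\bE\exp\big(e^{\beta T}|\xi|_a+\int_0^Te^{\beta s}\rho_s\,ds\big)<\infty$. Then \eqref{bsde} has a solution such that
\begin{align}\label{entropic}
 e^{\beta t}|Y_t|_a\le\log\bE_t\exp\Big(e^{\beta T}|\xi|_a+\int_t^Te^{\beta s}\rho_s\,ds\Big),\qquad 0\le t\le T .
\end{align}
\end{theorem}

\begin{theorem}\label{thm:peano}
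Let $\xi\in L^2$ and let $f$ be a driver with $|f(\cdot,y,\kz)|\le\rho+L(|y|+|\kz|)$, where $\rho\in L^{2,2}$. Then \eqref{bsde} has a solution in $\sS^2\times L^{2,2}$.
\end{theorem}

\begin{remark}\label{rem:scope}\
\begin{enumerate}
\item Taking $\{a_m\}=\{\pm e_1,\dots,\pm e_n\}$, we see that Theorem \ref{thm:main} applies to every driver with
\begin{align}\label{rowwise}
 |f^i(\cdot,y,\kz)|\le C\big(1+|y|+(1+|\kz|)|\kz^i|\big),\qquad 1\le i\le n .
\end{align}
This class contains \eqref{wang}.
\item The remaining hypothesis of Theorem \ref{thm:main} cannot be dropped, even for triangular drivers. Indeed, the counterexample of \cite{FdR11} has the triangular driver $(0,|z^1|^2+\tot|z^2|^2)$.
\item The exponent in Theorem \ref{thm:unbounded} is sharp for $\beta=0$. Let $n=1$, $f=\rho+\tot|\kz|^2$, $\{a_m\}=\{\pm1\}$ and $\xi\ge0$. For any solution, $\exp(Y+\int_0^\cdot\rho\,dt)$ is a positive local martingale. The integrability assumption is therefore necessary in this case.
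\item Under Malliavin regularity of $f$ and $\xi$, \cite[Theorem 3.5]{JZ22} also bounds $\kZ$ uniformly. We make no such claim, since for general $\xi\in\linf$ it fails even when $f=0$.
\end{enumerate}
\end{remark}

\subsection{Existence under an a-priori bound}

All three theorems follow from one criterion, which reduces existence to a pathwise bound on solutions of damped equations.

\begin{definition}
Let $\xi\in L^2$. A pair $(Y,\kZ)\in\sS^2\times L^{2,2}$ is a \define{damped solution} of \eqref{bsde} if there is a progressive $[0,1]$-valued process $\theta$ such that $g=\theta f(\cdot,Y,\kZ)$ is bounded and
\[
 Y=\xi+\ict g\,dt-\ict\kZ\,d\kB .
\]
It has \define{level $k$} if $\theta$ can be chosen equal to $1$ wherever $|f(\cdot,Y,\kZ)|\le k$.
\end{definition}

The next definition adapts the Lyapunov functions of \cite{XZ18}. Test functions which turn solutions into submartingales are also used in \cite{JZ22b} to pass to the limit in quadratic systems.

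\begin{definition}\label{def:lyap}
A function $h\in C^2(\R^n)$ is an \define{$R$-Lyapunov function} for $f$ if, for some nonnegative $\ell\in L^{1,0}$,
\begin{align}\label{lyap}
 \tot D^2h(y)[\kz]-\big(Dh(y)f(\cdot,y,\kz)\big)^+\ge|\kz|^2-\ell\quad\text{for }|y|\le R\text{ and all }\kz .
\end{align}
We write $f\in\lya$ if the following hold for every $R>0$.
\begin{enumerate}
\item There are a constant $C$ and $\ell\in L^{1,0}$ such that $|f(\cdot,y,\kz)|\le\ell+C|\kz|^2$ for $|y|\le R$.
\item For all $p\ne q$ with $|p|,|q|\le R$, there is an $R$-Lyapunov function $h$ with $h(q)>h(p)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:abstract}
Let $\xi\in L^2$ and $f\in\lya$. Suppose that there is $\Gamma\in\sS^0$ such that $|Y|\le\Gamma$ for every damped solution $(Y,\kZ)$. Then there exist a solution $(Y,\kZ)$ of \eqref{bsde} and damped solutions $(\Yk,\Zk)$ such that
\begin{align}\label{conv}
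 \sup_{t}|\Yk_t-Y_t|+\int_0^T|\Zk-\kZ|^2dt\to0\quad\text{in probability}.
\end{align}
\end{theorem}

Theorem \ref{thm:compact} gives convergence only at dyadic times, which by itself does not control quadratic terms. The following lemma will improve it to uniform convergence.

\begin{lemma}\label{lem:sub}
Let $\Sk$ be continuous submartingales with $|\Sk|\le c$, and suppose that $\Sk_t\to S_t$ in probability for each $t\in\bT$.
\begin{enumerate}
\item Almost surely, $\sup\{S_s-S_t:s,t\in\bT,\ 0\le t-s\le\delta\}\to0$ as $\delta\to0$.
\item If $S$ extends to a process in $\sS^0$, then $\sup_{t\in[0,T]}(\Sk_t-S_t)^+\to0$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The limit $(S_t)_{t\in\bT}$ is a submartingale bounded by $c$. Let $A^N$ be the nondecreasing predictable part of its Doob decomposition along $\bT_N=\{t_j\}$, with $A^N_0=0$. Then
\[
 \bE(A^N_T)^2\le2\,\bE\sum_j(A^N_{t_{j+1}}-A^N_{t_j})\,\bE_{t_j}[S_T-S_{t_j}]\le4c\,\bE A^N_T\le8c^2 .
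\]
Along a subsequence, $A^N_T$ thus converges weakly in $L^2$ to some $\alpha$. Let $M$ be the continuous martingale with terminal value $S_T-\alpha$. For $t\in\bT$ and large $N$ we have $A^N_t=S_t-\bE_t[S_T-A^N_T]$, which converges weakly to $S_t-M_t$ along the same subsequence. Hence $S-M$ is a.s.\ nondecreasing on $\bT$. This gives $S_s-S_t\le M_s-M_t$ for $s\le t$, and part 1 follows.

For part 2, let $w_N=\sup\{|S_t-S_s|:|t-s|\le T2^{-N}\}$. Given $t$, let $t'$ be the first point of $\bT_N$ in $[t,T]$. Then
\[
 \Sk_t-S_t\le\bE_t[\Sk_{t'}-S_t]\le\bE_t\Big[\max_{s\in\bT_N}|\Sk_s-S_s|+w_N\Big].
\]
The outer terms are continuous in $t$, so a.s.\ the inequality between them holds for all $t$. Doob's maximal inequality yields $\limsup_k\bP[\sup_t(\Sk_t-S_t)>\eps]\le\bE[w_N]/\eps$, and the right side vanishes as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
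\emph{Step 1: convergence at dyadic times.} Let $\sA_k$ be the set of families $(Y_t)_{t\in\bT}$ coming from damped solutions of level $k$. These sets decrease in $k$ and lie in $\sX_{\bT}$. The driver $kf/(|f|\vee k)$ is bounded, so $\sA_k\ne\emptyset$ by Proposition \ref{pro:bounded}. Two damped solutions of level $k$ can be pasted on $[t,T]$ along an event in $\sF_t$. Proposition \ref{pro:bounded}, applied on $[0,t]$ to the same bounded driver, extends the result to a damped solution of level $k$. So $\sA_k$ is backward decomposable.

By Theorem \ref{thm:compact}, there are damped solutions $(\Yk,\Zk)$ of level $k$ such that $\Yk_t\to Y_t$ in probability for each $t\in\bT$. We write $\gk=\theta^{(k)}f(\cdot,\Yk,\Zk)$ for their damped drivers.

\emph{Step 2: localization.} Put $\Gamma^*_t=\sup_{s\le t}\Gamma_s$ and $\Omega_R=\{\Gamma^*_T<R-1\}$ for $R\in\N$. These events increase to $\Omega$. Let $h$ be an $R$-Lyapunov function, with $\ell$ as in \eqref{lyap}. After subtracting a constant, we may assume that $h(y)\le0$ for $|y|\le R$. For $J\in\N$ define
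\[
 \chi=1\wedge\Big(R-\Gamma^*-\frac1J\int_0^\cdot\ell\,dt\Big)^+,\qquad \Sk=\chi\,h(\Yk)+\int_0^\cdot\chi\,\ell\,dt .
\]
The process $\chi$ is continuous, adapted and nonincreasing. On $\{\chi>0\}$, which carries the measure $d\chi$, we have $|\Yk|\le R$ and $\int_0^\cdot\ell\,dt\le JR$. It follows that $h(\Yk)\,d\chi\ge0$ and that $|\Sk|\le c\coloneqq\max_{|y|\le R}|h(y)|+JR$. It\^o's formula gives
\[
 d\Sk=\chi\Big(\tot D^2h(\Yk)[\Zk]-Dh(\Yk)\gk+\ell\Big)dt+h(\Yk)\,d\chi+\chi\,Dh(\Yk)\Zk\,d\kB .
\]
By \eqref{lyap}, the coefficient of $dt$ is at least $\chi|\Zk|^2$. Hence $\Sk$ is a bounded submartingale and $\bE\int_0^T\chi|\Zk|^2dt\le2c$. Moreover, $\Sk_t\to\chi_th(Y_t)+\int_0^t\chi\ell\,ds$ in probability for $t\in\bT$.

The events $\{\chi_T=1\}$, on which $\chi\equiv1$, increase with $J$, and their union contains $\Omega_R$. Letting first $J$ and then $R$ grow, we conclude that
\begin{align}\label{tight}
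 \text{the sequence }\int_0^T|\Zk|^2dt\text{ is bounded in probability.}
\end{align}
In the same way, part 1 of Lemma \ref{lem:sub} shows that every $R$-Lyapunov function $h$ satisfies
\begin{align}\label{nodrop}
 \lim_{\delta\to0}\,\sup\{h(Y_s)-h(Y_t):s,t\in\bT,\ 0\le t-s\le\delta\}=0\quad\text{a.s.\ on }\Omega_R .
\end{align}

\emph{Step 3: uniform convergence.} Fix $R$ and $\eps>0$. By Definition \ref{def:lyap} and compactness, there are finitely many $R$-Lyapunov functions $h_1,\dots,h_r$ and a number $\eta>0$ such that
\begin{align}\label{sep}
 \max_i\big(h_i(q)-h_i(p)\big)\ge\eta\quad\text{whenever }|p|,|q|\le R\text{ and }|p-q|\ge\eps .
\end{align}
Use this with $q=Y_s$ and $p=Y_t$. By \eqref{nodrop}, a.s.\ on $\Omega_R$ we have $|Y_s-Y_t|<\eps$ for all sufficiently close $s,t\in\bT$. Since $R$ and $\eps$ are arbitrary, $Y$ is a.s.\ uniformly continuous on $\bT$. It extends to a process $Y\in\sS^0$ with $|Y|\le\Gamma$.

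Part 2 of Lemma \ref{lem:sub} now applies to the submartingales of Step 2. Letting $J\to\infty$, we obtain
\[
 1_{\Omega_R}\sup_t\big(h_i(\Yk_t)-h_i(Y_t)\big)^+\to0\quad\text{in probability, for }1\le i\le r .
\]
By \eqref{sep} with $q=\Yk_t$ and $p=Y_t$, the probability of $\Omega_R\cap\{\sup_t|\Yk_t-Y_t|\ge\eps\}$ tends to $0$. Thus $\sup_t|\Yk_t-Y_t|\to0$ in probability.

\emph{Step 4: the equation.} By \eqref{tight} and the growth condition in Definition \ref{def:lyap}, the sequence $\int_0^T|\gk|\,dt$ is bounded in probability. Let $\Delta$ denote the difference between the terms with indices $k$ and $l$. Since $\Delta Y_T=0$, It\^o's formula gives
\[
 \int_0^T|\Delta\kZ|^2dt\le2\sup_t|\Delta Y_t|\int_0^T|\Delta g|\,dt+2\Big|\int_0^T(\Delta Y)^T\Delta\kZ\,d\kB\Big| .
\]
The first term on the right tends to $0$ in probability as $k,l\to\infty$. So does the second, because the quadratic variation of the stochastic integral is at most $\sup_t|\Delta Y_t|^2\int_0^T|\Delta\kZ|^2dt$. Hence \eqref{conv} holds for some $\kZ\in L^{2,0}$, and $\int\Zk d\kB\to\int\kZ\,d\kB$ uniformly in probability.

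Pass to a subsequence along which \eqref{conv} holds a.s., and fix $\omega$ outside a null set. The functions $F_k=f(\cdot,\Yk,\Zk)$ converge to $f(\cdot,Y,\kZ)$ in Lebesgue measure on $[0,T]$. They are uniformly integrable by the growth condition, because $|\Zk|^2$ converges in $L^1(dt)$. So they converge in $L^1(dt)$. Uniform integrability also gives
\[
 \int_0^T|\gk-F_k|\,dt\le\int_0^T|F_k|1_{\{|F_k|>k\}}\,dt\to0 .
\]
We may therefore pass to the limit in the equation for $(\Yk,\Zk)$, and $(Y,\kZ)$ solves \eqref{bsde}.
\end{proof}

\subsection{Existence in the general case}

It remains to construct Lyapunov functions and to bound the damped solutions. For the first task we use a one-sided version of the iterated exponentials of Bensoussan and Frehse \cite{BF02}; see also \cite{XZ18}. For $K\ge0$, $H\in C^2(\R^M)$, $x\in\R^M$ and $\kw\in(\R^d)^M$, set
\[
 \Phi_K(H)(x,\kw)=D^2H(x)[\kw]-K|\kw|\sum_{m=1}^M\partial_mH(x)\sum_{j\le m}|\kw^j| .
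\]
We write $u\prec v$ if $u\neq v$ and the first nonzero coordinate of $v-u$ is positive.

\begin{lemma}\label{lem:H}
Let $K\ge0$, $Q=[-r,r]^M$ and $u,v\in\R^M$. There is a smooth function $H$ on $\R^M$, with strictly positive first partial derivatives, such that $\Phi_K(H)(x,\kw)>0$ for all $x\in Q$ and $\kw\ne0$, and such that $H(u)<H(v)$ if $u\prec v$.
\end{lemma}

\begin{proof}
It suffices to find a function $G$ with these properties, except that $\Phi_K(G)>0$ is required only where $DG(x)\kw=0$. Indeed,
\[
 \Phi_K(e^{\lambda G})=\lambda e^{\lambda G}\big(\Phi_K(G)+\lambda|DG\,\kw|^2\big).
\]
For large $\lambda$ this is positive on the compact set $Q\times\{|\kw|=1\}$, so by homogeneity we can take $H=e^{\lambda G}$.

We argue by induction on $M$, for all $K,u,v$ at once. For $M=1$, take $G(x)=x$. For $M>1$, write $x=(x^1,\hat x)$ and $\kw=(\kw^1,\hat\kw)$. Let $\hat H$ be the function of $\hat x=(x^2,\dots,x^M)$ given by the induction hypothesis for $6K,\hat u,\hat v$, and set
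\[
 G(x)=\mu x^1+\hat H(\hat x),\qquad\text{where }\mu\ge\max_Q\sum_{m\ge2}\partial_m\hat H .
\]
Suppose that $u\prec v$. If $u^1=v^1$, then $G(u)<G(v)$ by the choice of $\hat H$. If $u^1<v^1$, the same holds once $\mu$ is large enough.

Now let $x\in Q$ and $\kw\ne0$ satisfy $DG(x)\kw=0$, and put $\Sigma=\sum_{m\ge2}\partial_m\hat H\sum_{2\le j\le m}|\kw^j|$. From $\mu|\kw^1|\le\sum_{m\ge2}\partial_m\hat H\,|\kw^m|$ we get $\mu|\kw^1|\le\Sigma$ and $|\kw^1|\le|\hat\kw|$. Thus $\hat\kw\ne0$, $|\kw|\le2|\hat\kw|$, and
\[
 \sum_{m}\partial_mG\sum_{j\le m}|\kw^j|=\mu|\kw^1|+|\kw^1|\sum_{m\ge2}\partial_m\hat H+\Sigma\le3\Sigma .
\]
Consequently $\Phi_K(G)(x,\kw)\ge\Phi_{6K}(\hat H)(\hat x,\hat\kw)>0$.
\end{proof}

\begin{lemma}\label{lem:h}
Let $b_1,\dots,b_M$ span $\R^n$ and let $R,K\geq0$. Suppose that for each $\eps>0$ there is a nonnegative $\ell^\eps\in L^{1,0}$ such that
\begin{align}\label{onesided}
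 b_m^Tf(\cdot,y,\kz)\le\ell^\eps+\eps|\kz|^2+K|\kz|\sum_{j\le m}|b_j^T\kz|\quad\text{for }|y|\le R\text{ and all }m,\kz .
\end{align}
If $(b_m^Tp)_m\prec(b_m^Tq)_m$, then there is an $R$-Lyapunov function $h$ with $h(q)>h(p)$. It satisfies \eqref{lyap} with $\ell=C\ell^\eps$, where $h$, $C$ and $\eps$ depend only on $R$, $K$, $(b_m)$, $p$ and $q$.
\end{lemma}

\begin{proof}
Write $\Lambda y=(b_m^Ty)_m$ and $\kw=(b_m^T\kz)_m$. Since the $b_m$ span $\R^n$, we have $|\kz|\le c_0|\kw|$ for some constant $c_0$. Take $H$ from Lemma \ref{lem:H} for the constant $2Kc_0$, the points $\Lambda p$ and $\Lambda q$, and a cube $Q$ containing $\{\Lambda y:|y|\le R\}$. By compactness and homogeneity, there is $c>0$ such that $\tot\Phi_{2Kc_0}(H)(x,\kw)\ge2c|\kz|^2$ for $x\in Q$.

Let $h_0=H\circ\Lambda$ and $c_1=\max_Q\sum_m\partial_mH$. We have $D^2h_0[\kz]=D^2H[\kw]$ and $Dh_0\,f=\sum_m\partial_mH\,b_m^Tf$. The derivatives $\partial_mH$ and the right side of \eqref{onesided} are nonnegative. So, for $|y|\le R$,
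\[
 \tot D^2h_0[\kz]-(Dh_0\,f)^+\ge2c|\kz|^2-c_1\big(\ell^\eps+\eps|\kz|^2\big).
\]
Take $\eps=c/c_1$ and $h=h_0/c$.
\end{proof}

\begin{proposition}\label{pro:inL}
A driver $f$ belongs to $\lya$ in each of the following cases.
\begin{enumerate}
\item The inequality \eqref{wab} holds for some positively spanning $\{a_m\}$ and some nonnegative $\rho\in L^{1,0}$.
\item For each $R$ there is $K$ such that, for each $\eps>0$ and some nonnegative $\ell^\eps\in L^{1,0}$,
\[
 |f^i(\cdot,y,\kz)|\le\ell^\eps+\eps|\kz|^2+K|\kz|\sum_{j\le i}|\kz^j|\quad\text{for }|y|\le R\text{ and all }i,\kz .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The growth condition follows from \eqref{span} in the first case and is immediate in the second. Let $p\ne q$.

In the first case, \eqref{onesided} holds for \emph{every} ordering $(b_m)$ of the vectors $a_m$, with
\begin{align}\label{elleps}
 K=\psi(R),\qquad \ell^\eps=\rho+LR+\psi(R)^2\max_m|a_m|^2/(4\eps).
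\end{align}
By \eqref{span}, some $a_m$ satisfies $a_m^T(q-p)>0$. We list it first and apply Lemma \ref{lem:h}. In the second case we apply Lemma \ref{lem:h} with $b_i=\pm e_i$, choosing the signs so that $b_i^T(q-p)\ge0$ for all $i$.
\end{proof}

\begin{remark}
The second case includes all triangular drivers, as well as drivers with the growth structure of \cite{BF02}. For these, Theorem \ref{thm:abstract} turns any pathwise bound on damped solutions into an existence result, whether or not the bound comes from (wAB).
\end{remark}

The bounds on $Y$ below follow standard lines; compare \cite{XZ18,JZ22} for the first and \cite{BH06} for the second. The right sides of \eqref{wab} and \eqref{abbeta} are nonnegative, so both inequalities remain true when $f$ is multiplied by $\theta\in[0,1]$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(Y,\kZ)$ be a damped solution. Since $\xi$ and $g$ are bounded, so are $Y$ and $\int\kZ\,d\kB$. In particular $\kZ\in\bmo$. Fix $m$ and set
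\[
 \kg=\psi(|Y|)(1+|\kZ|)\frac{a_m^T\kZ}{|a_m^T\kZ|}1_{\{a_m^T\kZ\ne0\}}\in\bmo .
\]
By \eqref{wab}, $a_m^Tg\le\rho+L|Y|+\kg\cdot a_m^T\kZ$. Girsanov's theorem then shows that $a_m^TY+\int_0^\cdot(\rho+L|Y|)\,dt$ is a bounded submartingale under the measure $\bQ$ of (F3). With $u(t)=\norm{\sup_{s\ge t}|Y_s|}_{\linf}$, we deduce from \eqref{span} that
\[
 u(t)\le c_a\Big(\max_m|a_m|\,\norm{\xi}_{\linf}+\norm{\rho}_{L^{1,\infty}}+L\int_t^Tu(s)\,ds\Big).
\]
Gronwall's lemma gives $|Y|\le R$, where $R\ge1$ depends only on $\norm{\xi}_{\linf}$, $\norm{\rho}_{L^{1,\infty}}$, $\{a_m\}$ and $L$. By Proposition \ref{pro:inL} and Theorem \ref{thm:abstract}, \eqref{bsde} has a solution $(Y,\kZ)$ with $|Y|\le R$.

Let $h$ be the $R$-Lyapunov function constructed in Proposition \ref{pro:inL} for $p=0$ and $q=e_1$. By Lemma \ref{lem:h} and \eqref{elleps}, it satisfies \eqref{lyap} with $\ell=C(1+\rho)$, where $h$ and $C$ depend only on $R$, $\{a_m\}$, $L$ and $\psi$. It\^o's formula and localization give, for each stopping time $\tau$,
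\[
 \bE_\tau\int_\tau^T|\kZ|^2dt\le2\max_{|y|\le R}|h(y)|+C\big(T+\norm{\rho}_{L^{1,\infty}}\big).
\]
This is the $\bmo$ estimate. The last assertion is \cite[Proposition 3.11]{JZ22}, which states that a triangular driver and a bounded terminal condition admit at most one solution in $\sibm$. That proposition does not assume Malliavin regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
We have $\xi\in L^2$ by \eqref{span}, and $f\in\lya$ by the first case of Proposition \ref{pro:inL}. Let $(Y,\kZ)$ be a damped solution and put $V=|Y|_a$. By \eqref{abbeta} and It\^o's formula, each process $\exp(a_m^TY+\int_0^\cdot(\rho+\beta V)\,dt)$ is a continuous local submartingale. So is their maximum $U=\exp(V+\int_0^\cdot(\rho+\beta V)\,dt)$. Write $dU=U(dN+dA)$, where $N$ is a continuous local martingale and $A$ is continuous and nondecreasing. The process
\[
 X_t=e^{\beta t}V_t+\int_0^te^{\beta s}\rho_s\,ds
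\]
then satisfies $dX=e^{\beta t}(dN+dA-\tot d\langle N\rangle)$. Since $e^{2\beta t}\ge e^{\beta t}$, it follows that $e^X$ is a local submartingale.

As $g$ is bounded, $V_t\le\bE_t|\xi|_a+C$ for a constant $C$ which depends on the damped solution. By Jensen's inequality, $e^{X_t}\le C'\,\bE_t[e^{X_T}]$, and $e^{X_T}$ is integrable by assumption. Hence $e^X$ is of class (D), so $e^{X_t}\le\bE_t[e^{X_T}]$. This is \eqref{entropic} for damped solutions. The right side of \eqref{entropic} belongs to $\sS^0$, so Theorem \ref{thm:abstract} applies in view of \eqref{span}. The solution it produces inherits \eqref{entropic} by \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peano}]
We have $f\in\lya$ by the second case of Proposition \ref{pro:inL}. With $\lambda=1+2L+2L^2$, every damped solution satisfies $2Y^Tg\le\rho^2+\lambda|Y|^2+\tot|\kZ|^2$. It\^o's formula for $e^{\lambda t}|Y_t|^2$ gives
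\[
 |Y_t|^2+\tot\,\bE_t\int_t^T|\kZ|^2ds\le\Gamma_t^2\coloneqq e^{\lambda T}\,\bE_t\Big[|\xi|^2+\int_0^T\rho^2ds\Big].
\]
Theorem \ref{thm:abstract} yields a solution, and $Y,\kZ\in L^{2,2}$ by Fatou's lemma. Then $f(\cdot,Y,\kZ)\in L^{2,2}$, and \eqref{bsde} shows that $Y\in\sS^2$.
\end{proof}

\subsection{A non-uniqueness example}

The driver below satisfies every hypothesis of \cite[Theorem 3.5]{JZ22} except triangularity. The construction borrows the martingale on a circle from \cite[Example 2.3]{JZ22}. Examples with the polynomial drivers \eqref{wang} are given in \cite{Wan26}.

\begin{example}\label{exa:nonunique}
Let $n=2$, $d=1$ and $e=(1,1)$. Choose a smooth map $\phi:\R^2\to\R^2$, supported in $\{|v-e|\le1/2\}$, such that $\phi(v_1,v_2)=\tot(v_2-1,\,1-v_1)$ for $|v-e|\le1/4$. With $\sigma_t=(T-t)^{-1/2}$, set
\[
 f(t,z)=\sigma_t^2\,\phi(z/\sigma_t)\quad\text{for }t<T,\qquad f(T,z)=0 .
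\]
On the support of $f(t,\cdot)$ we have $\sigma_t\le2|z^i|$ for $i=1,2$. Therefore $|f^i|\le C|z^i|^2$ and $|\partial f/\partial z|\le C|z|$. So $f$ is deterministic, is quadratic in the sense of \cite{JZ22}, and satisfies (AB) with $\rho=0$ and the vectors $\pm2Ce_i$.

Let $\tau$ be the exit time of $\int_0^\cdot\sigma\,dB$ from $(-\pi,\pi)$, and let $X=\int_0^{\cdot\wedge\tau}\sigma\,dB$. Since $\int_0^T\sigma^2dt=\infty$, we have $\tau<T$ and $X_T=\pm\pi$ a.s. For $|r|\le1/4$, define
\[
 Y=Xe+r(1+\cos X,\ \sin X),\qquad Z=\sigma1_{[0,\tau)}\big(e+r(-\sin X,\ \cos X)\big).
\]
This pair is in $\sibm$ because $X$ is a bounded martingale. By It\^o's formula,
\[
 dY=-\tfrac r2\sigma^21_{[0,\tau)}(\cos X,\sin X)\,dt+Z\,dB=-f(t,Z)\,dt+Z\,dB .
\]
The terminal value $Y_T=X_Te$ does not depend on $r$, while $Y_0=(2r,0)$. The equation thus has a continuum of solutions in $\sibm$.
\end{example}

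\section{A non-triangular game}\label{sec:game}

We now apply Theorem \ref{thm:main} to a game in which $n$ players control the drift of the state $\kB$. In contrast to \cite[Section 4]{JZ22}, no asymmetry between the players is needed.

Player $i$ chooses a process $u^i\in\bmo$ with values in a nonempty closed subset $U_i$ of a Euclidean space. We put $U=\prod_iU_i$. The drift $\kb(t,\omega,u)\in\R^d$ and the running costs $c^i(t,\omega,u)\in\R$ are progressive, are continuous in $u\in U$, and satisfy $|\kb|\le L(1+|u|)$ and $|c^i|\le L(1+|u|^2)$. The terminal costs $\xi^i$ are arbitrary bounded $\sF_T$-measurable random variables. By (F3), each profile $u=(u^1,\dots,u^n)$ defines a probability measure and finite costs through
\[
 \frac{d\bP^u}{d\bP}=\mathcal E\Big(\int\kb(\cdot,u)\,d\kB\Big)_T,\qquad J^i(u)=\bE^{\bP^u}\Big[\xi^i+\int_0^Tc^i(\cdot,u)\,dt\Big].
\]
A profile is a Nash equilibrium if no player $i$ can lower $J^i$ by changing $u^i$ alone.

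Let $\mathcal L^i(\cdot,u,\kz)=c^i(\cdot,u)+\kz^i\cdot\kb(\cdot,u)$. We impose the usual Isaacs condition: there is a $U$-valued map $u^*(t,\omega,\kz)$, progressive and continuous in $\kz$, such that $|u^*|\le L(1+|\kz|)$ and $u^*(t,\omega,\kz)$ is a Nash equilibrium of the static game with costs $\mathcal L^i(t,\omega,\cdot,\kz)$. The associated driver is
\[
 f^i(\cdot,\kz)=\mathcal L^i\big(\cdot,u^*(\cdot,\kz),\kz\big).
\]

\begin{proposition}\label{pro:game}
If $f$ satisfies (wAB), then the game has a Nash equilibrium. This is the case, in particular, if
\begin{align}\label{cost}
 |c^i(\cdot,u^*(\cdot,\kz))|\le C\big(1+(1+|\kz|)|\kz^i|\big),\qquad1\le i\le n .
\end{align}
\end{proposition}

\begin{proof}
The bound \eqref{cost} implies \eqref{rowwise}, and hence (wAB). Let $(Y,\kZ)\in\sibm$ be a solution given by Theorem \ref{thm:main}, and put $\hat u=u^*(\cdot,\kZ)\in\bmo$. Suppose that the profile $u$ differs from $\hat u$ at most in the $i$-th component. The Isaacs condition gives
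\[
 f^i(\cdot,\kZ)-\kZ^i\cdot\kb(\cdot,u)\le c^i(\cdot,u),
\]
with equality when $u=\hat u$. By Girsanov's theorem and (F3), $\int\kZ^i\cdot(d\kB-\kb(\cdot,u)\,dt)$ is a $\bP^u$-martingale. Taking $\bP^u$-expectations in the $i$-th row of \eqref{bsde}, we obtain $Y^i_0\le J^i(u)$, with equality when $u=\hat u$.
\end{proof}

Condition \eqref{cost} is automatic when $U$ is compact. This gives a path-dependent counterpart, for bounded data, of the Markovian equilibrium theorem of \cite{HLP97}. The condition also holds when the sets $U_i\subseteq\R^d$ are closed and convex, $\kb=\sum_ju^j$, and $c^i=h^i+\tot|u^i|^2$ with $h^i$ bounded and progressive. In that case the Isaacs condition holds, with $u^{*,i}$ the projection of $-\kz^i$ onto $U_i$. Up to a change of sign, the case $n=2$, $d=1$, $U_i=\R$, $h^i=0$ is the game posed in \cite[Section 6.4]{Jac23} and solved in \cite{Wan26}.

\begin{remark}
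Kardaras, Xing and \v Zitkovi\'c \cite{KXZ22} characterize the equilibria of an incomplete market with $n$ exponential investors by a system with $d=2$, $\kz^i=(\mu^i,\nu^i)$ and
\[
 f^i(\kz)=-\tot|\nu^i|^2+\tot\bar\mu^2-\bar\mu\,\mu^i,\qquad\bar\mu=\sum_j\alpha^j\mu^j,
\]
where the weights $\alpha^j>0$ sum to $1$. It is solved in \cite{KXZ22} under smallness conditions, and in \cite{XZ18} for Markovian endowments. Here $-f^i\le\tot|\kz^i|^2$ and $\alpha^Tf\le0$, so (AB) holds with the vectors $-e_1,\dots,-e_n,\alpha$. By Theorem \ref{thm:main}, the system has a solution in $\sibm$ for all bounded endowments.
\end{remark}

\begin{thebibliography}{KXZ22}

\bibitem[BF02]{BF02} A.~Bensoussan and J.~Frehse, \emph{Smooth solutions of systems of quasilinear parabolic equations}, ESAIM Control Optim. Calc. Var. \textbf{8} (2002), 169--193.

\bibitem[BR14]{BR14} N.~Bouchemella and P.~Raynaud de Fitte, \emph{Weak solutions of backward stochastic differential equations with continuous generator}, Stochastic Process. Appl. \textbf{124} (2014), 927--960.

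\bibitem[Bou]{Bou} N.~Bourbaki, \emph{Theory of sets}, Ch.~III, \S7.4, and \emph{General topology}, Ch.~II, \S3.5, Springer.

\bibitem[BH06]{BH06} P.~Briand and Y.~Hu, \emph{BSDE with quadratic growth and unbounded terminal value}, Probab. Theory Related Fields \textbf{136} (2006), 604--618.

\bibitem[BER05]{BER05} R.~Buckdahn, H.-J.~Engelbert and A.~R\u a\c scanu, \emph{On weak solutions of backward stochastic differential equations}, Theory Probab. Appl. \textbf{49} (2005), 16--50.

\bibitem[CN15]{CN15} P.~Cheridito and K.~Nam, \emph{Multidimensional quadratic and subquadratic BSDEs with special structure}, Stochastics \textbf{87} (2015), 871--884.

\bibitem[FHT23]{FHT23} S.~Fan, Y.~Hu and S.~Tang, \emph{Multi-dimensional backward stochastic differential equations of diagonally quadratic generators: the general result}, J. Differential Equations \textbf{368} (2023), 105--140.

\bibitem[FHT25]{FHT25} S.~Fan, Y.~Hu and S.~Tang, \emph{Multi-dimensional non-Markovian backward stochastic differential equations of interactively quadratic generators}, Electron. J. Probab. \textbf{30} (2025), 1--57.

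\bibitem[FHT26]{FHT26} S.~Fan, Y.~Hu and S.~Tang, \emph{Systems of quadratic BSDEs with unbounded terminal data}, arXiv:2611.29271, 2026.

\bibitem[FdR11]{FdR11} C.~Frei and G.~dos Reis, \emph{A financial market with interacting investors: does an equilibrium exist?}, Math. Financ. Econ. \textbf{4} (2011), 161--182.

\bibitem[HLP97]{HLP97} S.~Hamad\`ene, J.-P.~Lepeltier and S.~Peng, \emph{BSDEs with continuous coefficients and stochastic differential games}, Backward stochastic differential equations, Pitman Res. Notes Math. Ser., vol.~364, 1997, pp.~115--128.

\bibitem[HR19]{HR19} J.~Harter and A.~Richou, \emph{A stability approach for solving multidimensional quadratic BSDEs}, Electron. J. Probab. \textbf{24} (2019), 1--51.

\bibitem[HSZ26]{HSZ26} U.~Horst, E.~Schmidek and H.~Zhang, \emph{Multidimensional quadratic BSDEs with weak interactions and their applications in mean-field games of controls}, arXiv:2606.27640, 2026.

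\bibitem[HT16]{HT16} Y.~Hu and S.~Tang, \emph{Multi-dimensional backward stochastic differential equations of diagonally quadratic generators}, Stochastic Process. Appl. \textbf{126} (2016), 1066--1086.

\bibitem[Jac23]{Jac23} J.~Jackson, \emph{The reverse H\"older inequality for matrix-valued stochastic exponentials and applications to quadratic BSDE systems}, Stochastic Process. Appl. \textbf{160} (2023), 1--32.

\bibitem[J\v Z22a]{JZ22} J.~Jackson and G.~\v Zitkovi\'c, \emph{Existence and uniqueness for non-Markovian triangular quadratic BSDEs}, SIAM J. Control Optim. \textbf{60} (2022), 1642--1666. Numbering refers to arXiv:2101.12302.

\bibitem[J\v Z22b]{JZ22b} J.~Jackson and G.~\v Zitkovi\'c, \emph{A characterization of solutions of quadratic BSDEs and a new approach to existence}, Stochastic Process. Appl. \textbf{147} (2022), 210--225.

\bibitem[KS01]{KS01} Yu.~Kabanov and C.~Stricker, \emph{A teachers' note on no-arbitrage criteria}, S\'eminaire de Probabilit\'es XXXV, Lecture Notes in Math., vol.~1755, Springer, 2001, pp.~149--152.

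\bibitem[KX\v Z22]{KXZ22} C.~Kardaras, H.~Xing and G.~\v Zitkovi\'c, \emph{Incomplete stochastic equilibria with exponential utilities close to Pareto optimality}, Stochastic analysis, filtering, and stochastic optimization, Springer, 2022, pp.~267--292.

\bibitem[Kaz94]{Kaz94} N.~Kazamaki, \emph{Continuous exponential martingales and BMO}, Lecture Notes in Math., vol.~1579, Springer, 1994.

\bibitem[Kob00]{Kob00} M.~Kobylanski, \emph{Backward stochastic differential equations and partial differential equations with quadratic growth}, Ann. Probab. \textbf{28} (2000), 558--602.

\bibitem[LSM97]{LSM97} J.-P.~Lepeltier and J.~San Mart\'in, \emph{Backward stochastic differential equations with continuous coefficient}, Statist. Probab. Lett. \textbf{32} (1997), 425--430.

\bibitem[Luo20]{Luo20} P.~Luo, \emph{A type of globally solvable BSDEs with triangularly quadratic generators}, Electron. J. Probab. \textbf{25} (2020).

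\bibitem[MP03]{MP03} J.-F.~Mertens and T.~Parthasarathy, \emph{Equilibria for discounted stochastic games}, Stochastic games and applications, Kluwer, 2003, pp.~131--172.

\bibitem[PP90]{PP90} E.~Pardoux and S.~Peng, \emph{Adapted solution of a backward stochastic differential equation}, Systems Control Lett. \textbf{14} (1990), 55--61.

\bibitem[Pen99]{Pen99} S.~Peng, \emph{Open problems on backward stochastic differential equations}, Control of distributed parameter and stochastic systems, Kluwer, 1999, pp.~265--273.

\bibitem[Tev08]{Tev08} R.~Tevzadze, \emph{Solvability of backward stochastic differential equations with quadratic growth}, Stochastic Process. Appl. \textbf{118} (2008), 503--515.

\bibitem[Wan26]{Wan26} S.~Wang, \emph{Universal existence and generic uniqueness for quadratic BSDE systems in a two-player stochastic differential game}, arXiv:2609.29762, 2026.

\bibitem[X\v Z18]{XZ18} H.~Xing and G.~\v Zitkovi\'c, \emph{A class of globally solvable Markovian quadratic BSDE systems and applications}, Ann. Probab. \textbf{46} (2018), 491--550.

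\end{thebibliography}
\end{document}
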